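\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cost}{\mathsf{K}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\TV}{TV}

\begin{document}
\title{Two-lane exclusion processes beyond shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an Euler scale hydrodynamic limit, valid for all times, for particle systems with two coupled conservation laws and fixed jump rates. Particles move on two lanes, the rates on each lane depend on both lanes, and Bernoulli measures are stationary. Suppose that the initial densities have small total variation and lie near a point where the flux satisfies three explicit inequalities. Then the densities converge to Glimm's solution, through the formation and collision of shocks, and local equilibrium persists in the sense of relative entropy. The inequalities define an open set of models. We verify them for weakly coupled counter-flowing lanes and, at low density, for a standard two-lane model without assuming weak coupling.

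The proof uses no artificial viscosity, attractiveness, or exact formulas. Its main tool is a microscopic construction of generalized characteristics, along which the fluxes of mass and entropy are known up to an error controlled by the entropy dissipation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

The macroscopic evolution of a driven particle system is predicted by a simple recipe: assume local stationarity, compute the current in the stationary states, and solve the resulting conservation law. Borodin and Petrov \cite{BP} applied it to the exponential jump model, which describes traffic on an inhomogeneous road. They left local stationarity unproved, and confirmed the answer by exact formulas which stay valid when jams appear. One would like to know when the recipe survives shocks in systems that have no such formulas.

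For one conserved quantity, attractiveness gives an answer \cite{Rez}, \cite{BGRS}, also in a prescribed inhomogeneous medium \cite{Lan}, \cite{GKS}. Suppose, however, that the medium is itself a stream of particles which moves and reacts to the traffic. Then there are two conserved densities, the macroscopic equation is a hyperbolic system, and monotone coupling is unavailable. Yau's relative entropy method \cite{Yau} works until the first shock, see T\'oth and Valk\'o \cite{TV}. Going further is a long-standing problem \cite{KST}.

The closest earlier result is due to Fritz and T\'oth \cite{FT}, who derived the Leroux system in the presence of shocks. They add to the dynamics a symmetric stirring of rate $\gg N^{1/2}$, where $N$ is the size of the system, and they show that subsequential limits are entropy solutions, without uniqueness. At fixed rates, shocks in two-lane models have been studied by simulation and formal analysis \cite{PS}, \cite{PSa}, and special models have exact single shock solutions \cite{RS}. Apart from systems that reduce to scalar ones, such as multi-class exclusion, we know of no published hydrodynamic limit for a system with general shocks at fixed rates. For the related passage from viscous and kinetic equations to shocks see \cite{CKaV}, \cite{CKK}.

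There is also an analytic obstacle, since the particle system supplies only one entropy inequality. Chen, Krupa, and Vasseur \cite{CKV} proved, under global assumptions on the flux, that one inequality gives uniqueness of small $BV$ solutions among bounded solutions with strong traces. Krupa \cite{Kr} recently gave a system for which uniqueness fails without the trace assumption. Talamini \cite{Ta} obtains traces by using all entropies, about which we have no information.

\subsection{Two interacting lanes}

We consider exclusion processes on two copies of $\Z$. Particles keep their lane, and their rates depend on the nearby particles in both lanes. A basic example, from the families studied in \cite{PS}, \cite{PSa}, \cite{TV}, is counter-flow with a coupling constant $|\gamma|<1$. Let $\omega^i_x$ be the occupation number of site $x$ in lane $i$. Across the bond $(x,x+1)$, subject to exclusion,
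\begin{equation}\label{example}
\begin{aligned}
&\text{lane 1 particles jump left at rate }1-\tfrac\gamma2(\omega^2_x+\omega^2_{x+1}),\\
&\text{lane 2 particles jump right at rate }1+\tfrac\gamma2(\omega^1_x+\omega^1_{x+1}).
\end{aligned}
\end{equation}
Each lane plays for the other the role of the speed function of \cite{BP}. The recipe predicts
\begin{equation*}
\partial_tu_1-\partial_x\bigl[u_1(1-u_1)(1-\gamma u_2)\bigr]=0,\qquad
\partial_tu_2+\partial_x\bigl[u_2(1-u_2)(1+\gamma u_1)\bigr]=0 .
\end{equation*}

\subsection{Asymptotic behavior}

We rescale space and time by $N\to\infty$ and keep the rates fixed.
\begin{enumerate}[\quad\bf1.]
\item Our main result, Theorem \ref{main}, states that the prediction is correct for all times if the initial profile has small total variation and is close to a \emph{regular} density. The limit is Glimm's solution, which may contain infinitely many interacting shocks. Yau's estimate $o(N)$ for the relative entropy holds at every time.
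\item Regularity consists of three inequalities on the square of densities. Near the reference density they follow from strict hyperbolicity and genuine nonlinearity, so they only restrict the flux at distant states. They are stable under perturbations. For \eqref{example} they hold at all densities in $(0,\frac15]^2$ if $\gamma$ is small (depending on the density), and at small equal densities for every $|\gamma|<1$.
\item For all rates in our class, regular or not, every limit point has generalized characteristics with an arbitrary prescribed velocity field (Theorem \ref{chars}). This is the information that supplements the entropy inequality.
\end{enumerate}
We do not know whether regularity can be weakened to genuine nonlinearity alone. Large data and more than two conservation laws are not covered.

\subsection{Remark. Sources of the method}

The difficulty is that a shock might emit fine oscillations instead of dissipating entropy, and estimates on the Dirichlet form do not exclude oscillations of large wavelength. Our observation is that a microscopic marker can follow any chosen level set of the local density. Unless the system dissipates near the marker, the marker sees an equilibrium state on that level set. The resulting constraints are not convex, and they exclude the oscillations.

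The other ingredients adapt known ideas. Block estimates are standard \cite{KL}, and the comparison of microscopic and thermodynamic entropy goes back to Kosygina \cite{Ko}. Quadratic interaction functionals were used for exclusion by Varadhan \cite{Var}. Generalized characteristics are due to Dafermos \cite{Daf}, and potentials were combined with a single entropy in \cite{DOW}. The reduction of traces to a Liouville theorem in a half-plane follows \cite{Va}, \cite{Ta}. Weighted relative entropy with shifts \cite{LV}, \cite{GKV}, and its combination with front tracking \cite{CKV}, underlie Section \ref{sec:fronts}. Since our limits are a priori only measure-valued, we prove the versions that we need.

\subsection{Outline}

Section \ref{sec:model} defines the model and states the results. Section \ref{sec:micro} contains the probabilistic part of the proof. In Section \ref{sec:traces} we show that the fluxes on each side of a weak shock are those of a single state. Section \ref{sec:fronts} completes the proof by front tracking. Appendix \ref{app} verifies regularity in the examples.

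\section{Model and main results}\label{sec:model}

\subsection{Definition of the model}

A configuration is $\omega=(\omega_x)_{x\in\Z}$ with $\omega_x=(\omega^1_x,\omega^2_x)\in\{0,1\}^2$, and $(\tau_x\omega)_y=\omega_{x+y}$. For a bond $b=(x,i)$, the configuration $\omega^b$ is obtained by exchanging $\omega^i_x$ and $\omega^i_{x+1}$. The process has generator
\begin{equation*}
Lg(\omega)=\sum_bc_b(\omega)\bigl(g(\omega^b)-g(\omega)\bigr),\qquad c_{x,i}=c_{0,i}\circ\tau_x,
\end{equation*}
where $c_{0,i}\ge0$ are local functions. We assume that for some local function $\psi$,
\begin{equation}\label{rates}
c_b(\omega)+c_b(\omega^b)>0\ \text{ if }\omega^b\ne\omega,\qquad
\sum_{i=1}^2\bigl(c_{0,i}(\omega^{0,i})-c_{0,i}(\omega)\bigr)=\psi(\tau_1\omega)-\psi(\omega).
\end{equation}
The second condition makes the Bernoulli product measures $\pi_u$ with lane densities $u\in\U:=[0,1]^2$ stationary. The one-site marginal is also denoted by $\pi_u$. For \eqref{example} one takes $\psi=\omega^2_0-\omega^1_0+\gamma\omega^1_0\omega^2_0$.

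\subsection{Hydrodynamics}

Write $\hat g(u)=\int g\,d\pi_u$. The current in lane $i$ is $J_i=c_{0,i}\cdot(\omega^i_0-\omega^i_1)$. Put $f=(\hat J_1,\hat J_2)$ and $\Psi=\hat\psi$; these are polynomials. Multiplying the identity in \eqref{rates} by $\sum_{|x|\le n}x(\omega^i_x-u_i)$ with large $n$ and integrating gives the Onsager relation $f_i=u_i(1-u_i)\partial_i\Psi$. Hence the functions
\begin{equation*}
\eta(u)=\sum_i\bigl(u_i\log u_i+(1-u_i)\log(1-u_i)\bigr),\qquad q=\nabla\eta\cdot f-\Psi
\end{equation*}
are continuous on $\U$ and satisfy $\nabla q=\nabla\eta\,Df$. The macroscopic problem is
\begin{equation}\label{pde}
\partial_tu+\partial_xf(u)=0,\qquad \partial_t\eta(u)+\partial_xq(u)\le0,\qquad u(0,\cdot)=u_0.
\end{equation}

Fix $k_*\in(0,1)^2$. Assume that near $k_*$ the matrix $Df$ has eigenvalues $\lambda_1<\lambda_2$ and right eigenvectors with $r_i\cdot\nabla\lambda_i=1$. (This is strict hyperbolicity and genuine nonlinearity.) Let $l_1,l_2$ be the dual basis. We use two known facts.
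\begin{enumerate}[\quad$\bullet$]
\item Solutions of \eqref{pde} given by Glimm's scheme form an $L^1$-Lipschitz semigroup with finite speed of propagation, on a domain containing all functions in $k_*+L^1$ of sufficiently small total variation \cite{Gl}, \cite{Br}. By finite speed, this defines the \emph{Glimm solution} whenever $\|u_0-k_*\|_\infty+\TV(u_0)$ is small.
\item A weak solution of \eqref{pde} which is continuous in time in $L^1$ and takes values in that domain is a trajectory of the semigroup \cite[Theorem 1.1]{BG}.
\end{enumerate}

\subsection{Regular densities}

For $u\in\U$, $k$ near $k_*$, and $\theta\in\R$ define
\begin{align*}
\eta(u|k)&=\eta(u)-\eta(k)-\nabla\eta(k)\cdot(u-k),&
q(u|k)&=q(u)-q(k)-\nabla\eta(k)\cdot(f(u)-f(k)),\\
e_i^\theta(u|k)&=l_i(k)\cdot(u-k)+\theta\eta(u|k),&
j_i^\theta(u|k)&=l_i(k)\cdot(f(u)-f(k))+\theta q(u|k),\\
\Theta_i^\theta(u|k)&=j_i^\theta(u|k)-\lambda_i(k)e_i^\theta(u|k),&
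\Delta(u|k)&=\det\bigl(u-k,f(u)-f(k)\bigr).
\end{align*}
Note that $\eta(u|k)$ is comparable to $|u-k|^2$ on all of $\U$.

\begin{definition}\label{regular}
The density $k_*$ is \emph{regular} if it is strictly hyperbolic and genuinely nonlinear, and there are $A_i,B_i,\alpha_3\in\R$, $\alpha_1,\alpha_2\ge0$, and $c>0$ such that for $k=k_*$, $i=1,2$, and all $u\in\U$:
\begin{enumerate}[\quad(R1)]
\item $\Theta_i^{A_i}\ge c|u-k|^2$;
\item $\Theta_i^{B_i}\le-c|u-k|^2$ whenever $e_i^{B_i}=0$;
\item $\alpha_1\Theta_1^{B_1}+\alpha_2\Theta_2^{B_2}+\alpha_3\Delta\ge c|u-k|^2$.
\end{enumerate}
\end{definition}

Let us expand these functions in $w_i=l_i(k)\cdot(u-k)$. Since $\eta''Df$ is symmetric, $\eta''r_i=\kappa_il_i$ with $\kappa_i>0$. With $c_1=r_2\cdot\nabla\lambda_1$ and $b_1=\frac12l_1\cdot f''(r_2,r_2)$ we get
\begin{equation}\label{taylor}
\Theta_1^\theta=\tfrac12w_1^2+c_1w_1w_2+\bigl(b_1+\tfrac\theta2\kappa_2(\lambda_2-\lambda_1)\bigr)w_2^2+O(|w|^3),
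\end{equation}
and similarly for $\Theta_2^\theta$. The quadratic part of $\Delta$ is a nonzero multiple of $w_1w_2$.

\begin{remark}
By \eqref{taylor}, the three inequalities can always be satisfied for $u$ near $k_*$. Choose $A_i$ to make the last coefficient in \eqref{taylor} large, and $B_i$ to make it $-\frac14$. Then take $\alpha_1=\alpha_2=1$, and let $\alpha_3$ cancel the mixed term.
\end{remark}

Using the Hessian near $k_*$ and compactness away from it, one sees that (R2) is equivalent to the existence of $M$ and $c>0$ with
\begin{equation}\label{R2}
\Theta_i^{B_i}-M\bigl(e_i^{B_i}\bigr)^2\le-c|u-k|^2\qquad\text{on }\U.
\end{equation}
The left sides of (R1), \eqref{R2}, and (R3) vanish to second order at $u=k$. Hence these inequalities persist under small changes of $k$, of the constants, and of $\Psi$ in $C^3(\U)$.

\begin{proposition}\label{examples}
\begin{enumerate}[\quad\bf1.]
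\item For \eqref{example} with $\gamma=0$, every $k_*\in(0,\frac15]^2$ is regular. Consequently, if $L_0$ is this generator and $L_1$ is any generator satisfying \eqref{rates}, then $k_*$ is regular for $EL_0+L_1$ for every large constant $E$.
\item For \eqref{example} with any $|\gamma|<1$, the density $(\epsilon,\epsilon)$ is regular for all small $\epsilon>0$.
\end{enumerate}
\end{proposition}
We prove this in Appendix \ref{app}.

\subsection{Hydrodynamic limit}

Let $u^\ell_x$ be the average of $\omega_y$ over $|y-x|\le\ell$. Put $\ell_N=\lceil N^{1/10}\rceil$ and $u^N(t,x)=u^{\ell_N}_{\lfloor Nx\rfloor}(Nt)$.

\begin{theorem}\label{main}
Assume \eqref{rates}, and let $k_*$ be regular. There is $\delta_*>0$ with the following property. Let $\|u_0-k_*\|_\infty+\TV(u_0)\le\delta_*$, let $u$ be the Glimm solution (right continuous in $x$), and let $\pi^N_t$ be the product measure with density $u(t,x/N)$ at site $x$.
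\begin{enumerate}[\quad\bf1.]
\item If $\omega(0)$ has law $\pi^N_0$, then for all $T,\delta>0$ there is $c>0$ such that for large $N$,
\begin{equation*}
\PP\Bigl(\int_0^T\!\!\int_{-T}^T|u^N-u|\,dx\,dt>\delta\Bigr)\le e^{-cN}.
\end{equation*}
\item Suppose that for every $R$ the law of $\omega(0)$ on $[-RN,RN]$ has relative entropy $o(N)$ with respect to $\pi^N_0$. Then the same holds for the law of $\omega(Nt)$ and $\pi^N_t$, for every $t>0$.
\end{enumerate}
\end{theorem}

\subsection{Limit states and characteristics}\label{sub:limit}

In this subsection only \eqref{rates} is assumed. The initial law is $\pi^N_0$, where $u_0$ has bounded variation and takes values in a compact subset of $(0,1)^2$.

\begin{definition}
A Young measure $\nu=(\nu_{t,x})$ with values in $\U$ is a \emph{limit state} if, along a subsequence, there are events $\mathcal A_N$ of probability $e^{-o(N)}$ such that the Young measures $\delta_{u^N}$ converge weakly to $\nu$, uniformly on $\mathcal A_N$. We write $\bar g(t,x)=\int g\,d\nu_{t,x}$.
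\end{definition}

\begin{proposition}\label{mv}
For every limit state there is a measure $\mu\ge0$ such that
\begin{equation}\label{mveq}
\partial_t\bar u+\partial_x\bar f=0,\qquad\partial_t\bar\eta+\partial_x\bar q=-\mu,\qquad
\overline{\det(u,f)}=\det(\bar u,\bar f).
\end{equation}
Moreover, $\bar u(0+)=u_0$ and $\bar\eta(0+)\le\eta(u_0)$.
\end{proposition}

We choose the weakly continuous version of $t\mapsto\bar u(t,\cdot)$ and the weakly right continuous version of $t\mapsto\bar\eta(t,\cdot)$. Collect a speed and the fluxes seen at that speed into the vector
\begin{equation*}
Z(\sigma,u)=\bigl(\sigma,\ f(u)-\sigma u,\ q(u)-\sigma\eta(u)\bigr)\in\R^4 .
\end{equation*}
For a Lipschitz curve $x=h(t)$ let
\begin{equation*}
Z^\pm_{h,\rho}(t)=\frac1\rho\int_\rho^{2\rho}\!\!\int Z(\dot h(t),u)\,\nu_{t,h(t)\pm y}(du)\,dy .
\end{equation*}
Testing \eqref{mveq} with piecewise linear functions of $x-h(t)$ gives three standard facts. The weak-$*$ limits $Z_h^\pm$ as $\rho\to0$ exist. Their difference is $Z_h^--Z_h^+=(0,0,m_h)$, where $m_h(t)\,dt$ is the restriction of $\mu$ to the graph of $h$. Finally, if another Lipschitz curve satisfies $|g-h|<\rho$ on $[t_0,t_1]$, then
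\begin{equation}\label{GG}
\Bigl|\int_{t_0}^{t_1}(Z_g^+-Z^+_{h,\rho})\,dt\Bigr|\le C\rho+\mu\bigl\{t_0<t<t_1,\ g(t)<x<h(t)+2\rho\bigr\}.
\end{equation}

A \emph{pair} $(e,j)$ is a linear combination of $(1,0)$, $(0,1)$, $(u_i,f_i)$, and $(\eta,q)$. For a pair, $j(u)-\sigma e(u)$ is an affine function of $Z(\sigma,u)$. We denote the value of this function at $Z_h^\pm$ by $\beta_h^\pm(e)$. It is the flux of $e$ through the corresponding side of $h$.

\begin{theorem}\label{chars}
Let $V\colon\U\to\R$ be continuous, and let $\mathcal K_V$ be the convex hull of $\{Z(V(u),u)\colon u\in\U\}$. There is a continuous increasing concave function $\varpi$ with $\varpi(0)=0$ and the following property. For every limit state and all $0\le t_0<t_1$ there is a Lipschitz curve $h$ on $[t_0,t_1]$, with either one of its endpoints prescribed, such that for almost every $t$,
\begin{equation*}
\min V\le\dot h(t)\le\max V,\qquad\dist\bigl(Z_h^\pm(t),\mathcal K_V\bigr)\le\varpi\bigl(m_h(t)\bigr).
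\end{equation*}
\end{theorem}
We call such a curve a \emph{$V$-characteristic}.

\section{From particles to characteristics}\label{sec:micro}

In this section $s$ is microscopic time. The measure $\Q$ is $\PP$ conditioned on an event of probability $e^{-\cost}$, we call $\cost$ the \emph{cost}, and $\E$ is expectation under $\Q$. By Jensen's inequality,
\begin{equation}\label{jensen}
\E F\le\cost+\log\E_{\PP}\,e^F .
\end{equation}
Positive constants $c,C$ may change from line to line and do not depend on the initial law. Fix $r\ge1$ such that $c_{0,i}$ and $\psi$ depend only on the sites in $[-r,r]$.

\subsection{Entropy of an interval}

For $I=[x_-,x_+]\subset\Z$, let $p_I$ be the law of $\omega(s)|_I$ under $\Q$. Put
\begin{equation*}
H_I=\sum_\omega p_I\log p_I,\qquad
D_x^I=\sum_{i,\omega}\Bigl(\sqrt{p_I(\omega^{x,i})}-\sqrt{p_I(\omega)}\Bigr)^2,\qquad
\mathsf D^I=\sum_{x_-+r\le x<x_+-r}D_x^I .
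\end{equation*}
Here $D^I_x$ is defined if $x,x+1\in I$, and it increases with $I$. Let $R_b=p_I(\omega^b)/p_I(\omega)$. Note that $R_b$ may differ from $1$ also for the bonds that cross an end of $I$.

\begin{lemma}\label{balance}
Let $I(s)$ be deterministic, piecewise constant, and longer than $4r$. Let $\Sigma$ be the sum of the increments of $H_I$ over the periods in which $I$ is constant. For $0<\alpha\le\frac12$,
\begin{equation*}
\Sigma+c\int\mathsf D^I\,ds\le\frac\cost\alpha+\int(\mathsf B_-+\mathsf B_+)\,ds,
\end{equation*}
where
\begin{equation*}
\mathsf B_\pm=\pm\E\,\psi(\tau_{x_\pm\mp r}\omega)+\sum_{b\text{ crossing }x_\pm}\E\,c_b\frac{R_b^\alpha-1}\alpha+C\sum_{|x-x_\pm|\le r}\sqrt{D^I_x}.
\end{equation*}
\end{lemma}
\begin{proof}
Since $\Q\le e^\cost\PP$, the law $p_I$ is Lipschitz in $s$. On a period $[s',s'']$ put $g_s=(p_I(s)+\epsilon)^\alpha$. The product over all periods of
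\begin{equation*}
\frac{g_{s''}(\omega(s''))}{g_{s'}(\omega(s'))}\exp\Bigl(-\int_{s'}^{s''}\frac{(\partial_s+L)g_s}{g_s}(\omega(s))\,ds\Bigr)
\end{equation*}
has $\PP$-mean one. Apply \eqref{jensen} to its logarithm and let $\epsilon\to0$. The term with $\partial_s$ is $\alpha$ times the increment of $\sum_\omega(p_I-\epsilon\log(p_I+\epsilon))$, which tends to zero. Since $\E R_b\le4$, dominated convergence gives
\begin{equation*}
\Sigma\le\frac\cost\alpha+\int\sum_b\E\,c_b\frac{R_b^\alpha-1}\alpha\,ds .
\end{equation*}
For bonds inside $I$ use $(R^\alpha-1)/\alpha\le2(\sqrt R-1)$. Those near the ends contribute at most $C\sqrt{D_x^I}$ by Cauchy--Schwarz. For the others $c_b$ depends only on $\omega|_I$, and
\begin{equation*}
\E\,2c_b(\sqrt{R_b}-1)=\E\bigl[c_b(\omega^b)-c_b(\omega)\bigr]-\sum_\omega c_b(\omega)\Bigl(\sqrt{p_I(\omega^b)}-\sqrt{p_I(\omega)}\Bigr)^2 .
\end{equation*}
By \eqref{rates}, the first terms telescope and the sums add up to at least $c\,\mathsf D^I$.
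\end{proof}

For $\alpha=\frac12$ we have $\mathsf B_\pm\le C$. Thus, if the length of a fixed interval $\Lambda$, the length of the time interval, and the cost are all $O(n)$, then
\begin{equation}\label{apriori}
\int\mathsf D^\Lambda\,ds\le Cn .
\end{equation}

\subsection{Local equilibrium}

\begin{lemma}\label{local}
Let $[x-\ell,x+\ell]\subset\Lambda$, and put $d_x=\ell^{-1/2}+\ell^2\max_{x-\ell\le y<x+\ell}\sqrt{D_y^\Lambda}$.
\begin{enumerate}[\quad\bf1.]
\item For local $g$ and $|G|\le1$ we have $\bigl|\E\bigl[(g(\tau_x\omega)-\hat g(u^\ell_x))G(u^\ell_x)\bigr]\bigr|\le C_gd_x$.
\item Let $\mathsf p$ be the conditional law of $\omega_x$ given $\omega|_{[x',x)}$, where $x'\in\Lambda$ and $x'\le x-\ell$. Then $\E|\mathsf p-\pi_{u^\ell_x}|\le Cd_x$. The same holds with left and right exchanged.
\item Let $\ell'\ge\ell$ and $[x-\ell',x+\ell']\subset\Lambda$. The probability that $|u^\ell_y-u^{\ell'}_x|>\ell^{-1/4}$ for some $|y-x|\le\ell'-\ell$ is at most $C\ell'e^{-c\sqrt\ell}+C(\ell')^4\sum_{x-\ell'\le y<x+\ell'}D_y^\Lambda$.
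\end{enumerate}
\end{lemma}
\begin{proof}
A permutation $\sigma$ of the block $[x-\ell,x+\ell]$, acting separately in each lane, is a product of $O(\ell^2)$ adjacent transpositions. Hence
\begin{equation}\label{perm}
\bigl\|\sqrt{p_\Lambda\circ\sigma}-\sqrt{p_\Lambda}\bigr\|_2\le C\ell^2\max_y\sqrt{D_y^\Lambda}.
\end{equation}
So $p_\Lambda$ is within $Cd_x$ in total variation of its average $\tilde p$ over $\sigma$. Under $\tilde p$, the block is uniformly distributed given $u_x^\ell$ and the outside. This proves the first claim.

Let $u'$ and $u''$ be the averages of $\omega$ over $[x-\ell,x)$ and $[x,x+\ell]$. Under $\tilde p$ both are within $C\ell^{-1/2}$ of $u_x^\ell$ in $L^1$, and the law of $\omega_x$ given $\omega|_{[x',x)}$ and $u''$ is $\pi_{u''}$. Therefore
\begin{equation*}
\bigl|\E\bigl[G\cdot(\mathbf 1_{\omega_x=a}-\pi_{u'}(a))\bigr]\bigr|\le Cd_x
\end{equation*}
for every function $|G|\le1$ of $\omega|_{[x',x)}$. Taking for $G$ the sign of $\mathsf p(a)-\pi_{u'}(a)$ proves the second claim.

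For the third, use \eqref{perm} on the larger block, together with the bound $p(\mathcal B)\le2p'(\mathcal B)+2\|\sqrt p-\sqrt{p'}\|_2^2$ for an event $\mathcal B$. Average over $\sigma$ and apply Hoeffding's inequality for sampling without replacement \cite{Ho}.
\end{proof}

\subsection{Flux through a moving wall}

A \emph{wall} consists of a deterministic Lipschitz path $X(s)$, a block size $\ell$, and a width $W\ge\ell^6$. Its position is $\lfloor X(s)+y\rfloor$, where $y$ is chosen once, uniformly in $[0,W]$. Its fluxes $\mathcal F$ and $\mathcal Q$ over a time interval are defined by
\begin{equation*}
\Bigl(\int\dot X\,ds,\ \mathcal F(X),\ \mathcal Q(X)\Bigr)=\frac1W\int_0^W\!\!\int\E\,Z\bigl(\dot X(s),u^\ell_{\lfloor X(s)+y\rfloor}(s)\bigr)\,ds\,dy .
\end{equation*}

\begin{proposition}\label{strip}
Consider a time interval $[s_0,s_1]$ of length $n$, and assume $\cost\le n$. Let two walls $X_-$ and $X_+$ of bounded speed lie in a spatial interval of length $O(n)$. Let $I(s)$ be the interval from the position of $X_-$ to that of $X_+$, and assume that it is always longer than $2(\ell_-+\ell_+)+4r$. Then, on average over the two positions,
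\begin{align*}
\bigl[H_I\bigr]_{s_0}^{s_1}+c\int\mathsf D^I\,ds&\le\mathcal Q(X_-)-\mathcal Q(X_+)+\mathrm{Err},\\
\Bigl|\Bigl[\E\sum_{x\in I}\omega_x\Bigr]_{s_0}^{s_1}-\mathcal F(X_-)+\mathcal F(X_+)\Bigr|&\le\mathrm{Err}.
\end{align*}
Here $\alpha\in(0,\frac12]$ is arbitrary, $\mathrm{Err}=C\alpha n+\cost/\alpha+n\varepsilon_\alpha(\min\ell_\pm)$, and $\varepsilon_\alpha(\ell)\to0$ as $\ell\to\infty$.
\end{proposition}
\begin{proof}
Let $\Lambda$ be a fixed interval of length $O(n)$ containing both walls with a margin. By \eqref{apriori}, the average of $d_x^2$ over the time and the width of a wall is at most $C/\ell+C\ell^5/W\le C/\ell$. So the errors in Lemma \ref{local} are small on average along each wall.

For a bond crossing $x_+$ we have $R_b=\mathsf p(\omega^b_{x_+})/\mathsf p(\omega_{x_+})$, where $\mathsf p$ is the conditional law of $\omega_{x_+}$ given the rest of $I$. Replacing the denominator by its maximum with a small $\epsilon$ changes $\E R_b^\alpha$ by at most $4\epsilon^{1-\alpha}$. The result is uniformly continuous in $\mathsf p$, so Lemma \ref{local} lets us replace $\mathsf p$ by $\pi_u$, where $u=u^\ell_{x_+}$, and then average with respect to $\pi_u$. Up to an average error $\varepsilon_\alpha(\ell)$, this bounds $\mathsf B_+$ above by the expectation of
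\begin{equation}\label{Qalpha}
\Psi(u)+\sum_i\int c_{0,i}\frac{R^\alpha-1}\alpha\,d\pi_u,\qquad R=\frac{\pi_u(\omega_0^{0,i})}{\pi_u(\omega_0)} .
\end{equation}
The weight $\pi_u(\omega_0)\pi_u(\omega_1)$ is unchanged by the exchange, so it is at most $\min(R,1/R)$. Therefore replacing $(R^\alpha-1)/\alpha$ by $\log R$ costs at most $C\alpha$, uniformly in $u$. This turns \eqref{Qalpha} into $\Psi-\nabla\eta\cdot f=-q(u)$. In the same way, $\mathsf B_-$ is bounded by $\E\,q(u^\ell_{x_-})$ and the same errors.

When a site $x$ is added to $I$, the chain rule shows that $H_I$ changes by $\E\sum\mathsf p\log\mathsf p$. By Lemma \ref{local} this is $\E\,\eta(u_x^\ell)$ up to a small error, and removing a site has the opposite effect. Averaging over $y$ turns the signed sum over the moves of a wall into an integral against $\dot X\,ds$, by the area formula. The first inequality now follows from Lemma \ref{balance}.

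The number of particles in $I$ changes through moves of the walls and jumps across its ends. The compensated signed count $\mathsf M$ of these jumps in one lane satisfies $\E_\PP\, e^{\pm\alpha\mathsf M}\le e^{C\alpha^2n}$. So \eqref{jensen} and the first part of Lemma \ref{local} give the second inequality.
\end{proof}

\subsection{Proof of Proposition \ref{mv}}\label{sub:mv}

Condition on $\mathcal A_N$, so that $\cost=o(N)$. Call a wall \emph{macroscopic} if its block size is $\ell_N$ and its path and width are fixed on the scale $N$. The fluxes of such a wall, divided by $N$, converge to the corresponding integrals against $\nu$. By the chain rule, Lemma \ref{local}, and \eqref{apriori},
\begin{equation}\label{kosygina}
H_I(s)=\sum_{x\in I}\E\,\eta\bigl(u_x^{\ell_N}(s)\bigr)+o(N)
\end{equation}
on average over $s$ in any macroscopic time interval. At time zero, the relative entropy with respect to $\pi_0^N$ is at most $\cost$. By \eqref{jensen} and independence, linear statistics of $\omega(0)$ have the same means as under $\pi^N_0$, up to $o(N)$. Hence $H_I(0)\le\sum_{x\in I}\eta(u_0(x/N))+o(N)$.

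Apply Proposition \ref{strip} to vertical macroscopic walls, let $N\to\infty$, and then let $\alpha\to0$. We obtain conservation of mass and the entropy inequality on almost every rectangle, including those based at $t=0$. This proves the first two relations in \eqref{mveq} and the initial conditions.

For the last relation, take a smooth $\varphi(t,x,y)$ with compact support in $t>0$ and apply Dynkin's formula to
\begin{equation*}
N^{-2}\sum_{x<y}\varphi(s/N,x/N,y/N)\,\omega^1_x\,\omega^2_y .
\end{equation*}
This process makes $O(N^2)$ jumps of size $O(N^{-2})$. By \eqref{jensen}, applied to $\pm N$ times its martingale, the expectation of the martingale tends to zero. In the drift, the normalized sums of one lane over half-lines converge uniformly, in $\Q$-probability, to deterministic limits. Indeed, they converge weakly, and Poisson bounds on the number of jumps make them asymptotically equicontinuous. The remaining local factors are averaged by Lemma \ref{local}. With $g=\omega^1_0J_2-\omega^2_1J_1$ we obtain
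\begin{equation*}
\iiint_{x<y}\bigl[\varphi_t\bar u_1(x)\bar u_2(y)+\varphi_x\bar f_1(x)\bar u_2(y)+\varphi_y\bar u_1(x)\bar f_2(y)\bigr]+\iint\varphi(t,x,x)\,\overline{\hat g}=0 .
\end{equation*}
By conservation of mass, the first integral equals $-\iint\varphi(t,x,x)\det(\bar u,\bar f)$. Thus $\overline{\hat g}=\det(\bar u,\bar f)$. Applying this to the stationary processes identifies $\hat g(u)=\det(u,f(u))$. \qed

\subsection{Proof of Theorem \ref{chars}}

We first show that for each $\epsilon>0$ there is $C_\epsilon$, independent of $t_0$, $t_1$, and the prescribed endpoint, and a curve with the required speeds such that
\begin{equation}\label{fixed}
\dist\Bigl(\frac1{t_1-t_0}\int_{t_0}^{t_1}Z_h^+\,dt,\ \mathcal K_V\Bigr)\le\epsilon+C_\epsilon\bar m,\qquad\bar m=\frac1{t_1-t_0}\int_{t_0}^{t_1}m_h\,dt .
\end{equation}
Replacing $N$ by $(t_1-t_0)N$, we may assume $t_1-t_0=1$. Fix a large $\ell$. Below, $o_\ell(1)$ denotes quantities which depend only on $\ell$, $V$, and the rates, and tend to zero as $\ell\to\infty$.

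\smallskip\noindent\textbf{Step 1 (the marker).}
Divide microscopic time into steps of length $\sqrt\ell$. Define a random piecewise linear path $X$ from the prescribed point: on a step that begins at time $s'$, its slope is $V(u^\ell_{\lfloor X(s')\rfloor}(s'))$. If the final point is prescribed, run this recursion backward in time. We never use that $X$ is adapted.

\smallskip\noindent\textbf{Step 2 (coarse conditioning).}
Record $\lfloor X\rfloor$ at the multiples of $\ell^{62}$. Condition on $\mathcal A_N$ and on the most likely record. The cost is at most $CN\ell^{-62}\log\ell$. Now $X$ and its $3\ell^6$-neighborhood stay in a deterministic tube of width $C\ell^{62}$. Along a subsequence, the rescaled tubes converge to a Lipschitz curve $h$.

Apply Proposition \ref{strip} with $\alpha=\ell^{-31}$ to the macroscopic walls which occupy the regions $\rho\le\pm(x-h(t))\le2\rho$. Since $|H_I|\le C\rho N$, we get
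\begin{equation}\label{tube}
\limsup_{\rho\to0}\limsup_{N\to\infty}\frac cN\int\mathsf D^I\,ds\le\bar m+C\ell^{-31}\log\ell .
\end{equation}
Call a time \emph{bad} if the tube contains two sites at distance at most $2\ell^6$ whose $\ell$-block averages differ by more than $2\ell^{-1/4}$. Use the third part of Lemma \ref{local} with $\ell'=3\ell^6$ and $\Lambda=I(s)$, and sum over the tube. By \eqref{tube}, for large $N$ the expected fraction of bad times is at most
\begin{equation*}
\mathsf b:=C\ell^{30}\bar m+o_\ell(1).
\end{equation*}

\smallskip\noindent\textbf{Step 3 (fine conditioning).}
Condition further on the event that this fraction is at most $2\mathsf b$, and then on the most likely path $X$. There are $O(\ell^2)$ possible slopes per step, so the total cost is at most $CN\ell^{-1/2}\log\ell$. Regard the now deterministic $X$ as a wall with block size $\ell$ and width $\ell^6$.

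Apply Proposition \ref{strip} to the two strips between $X$ and the macroscopic walls of Step 2, with $\alpha$ tending to zero slowly as $\ell\to\infty$. Let $N\to\infty$ and then $\rho\to0$. In the limit,
\begin{equation*}
\Bigl|\frac{\mathcal F(X)}N-\int\beta_h^+(u)\,dt\Bigr|\le o_\ell(1),\qquad
\int\beta_h^+(\eta)\,dt-o_\ell(1)\le\frac{\mathcal Q(X)}N\le\int\beta_h^-(\eta)\,dt+o_\ell(1).
\end{equation*}
The two integrals of $\beta_h^\pm(\eta)$ differ by $\bar m$.

By \eqref{jensen}, the expected total number of jumps across the ends of the blocks that determine the slopes, each during its own step, is $O(N)$. So such a block average changes by $O(\ell^{-1/2})$ during a step, on average. At a time which is not bad, it is within $2\ell^{-1/4}$ of every block average in the wall. Hence the mean of $|\dot X-V(u^\ell)|$ over the wall is at most $o_\ell(1)+C\mathsf b$. It follows that $N^{-1}(\int\dot X\,ds,\mathcal F,\mathcal Q)$ is within $o_\ell(1)+C\mathsf b$ of $\mathcal K_V$. Taking $\ell$ large proves \eqref{fixed}.

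\smallskip\noindent\textbf{Step 4 (all precisions at once).}
The function $\varpi_0(m)=\inf_\epsilon(\epsilon+C_\epsilon m)$ is concave, nondecreasing, and continuous, with $\varpi_0(0)=0$. Divide $[t_0,t_1]$ into periods of length $\rho$, and build a curve $g_\rho$ by using \eqref{fixed} successively on each period. For each period, let $m$ be $\rho^{-1}$ times the $\mu$-mass of the cone of points reachable during that period from the current point. Choose $\epsilon$ so that $\epsilon+C_\epsilon m\le\varpi_0(m)+\rho$.

A subsequence of $g_\rho$ converges uniformly to a curve $h$ as $\rho\to0$. The cones are disjoint and shrink to the graph of $h$. Fix a subinterval, and let $\bar m$ be the average of $m_h$ over it. By concavity, the average of $Z^+_{g_\rho}$ over the subinterval is asymptotically within $\varpi_0(\bar m)$ of $\mathcal K_V$. By \eqref{GG}, it is asymptotically within $\bar m$ of the average of $Z_h^+$. Lebesgue differentiation proves the theorem with $\varpi(m)=\varpi_0(m)+2m$. \qed

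\section{One-sided traces}\label{sec:traces}

From now on $k_*$ is regular. The next statement says that a weak shock does not emit oscillations.

\begin{proposition}\label{traces}
For every $\delta>0$ there is $\delta'>0$ such that the following holds for every limit state, every Lipschitz curve $h$, each $i$, each sign, and almost every $t$. If
\begin{equation*}
\bigl|Z_h^\pm(t)-Z(\lambda_i(k_*),k_*)\bigr|\le\delta',
\end{equation*}
then $Z_h^\pm(t)=Z(\dot h(t),k)$ for some $k$ with $|k-k_*|\le\delta$.
\end{proposition}
\begin{proof}
We treat $i=1$ and the sign $+$. The other cases are the same after exchanging the indices or reflecting $x$. We write $\varepsilon$ for quantities that tend to zero with $\delta'$.

\smallskip\noindent\textbf{Step 1 (blow-up).}
Let $t_*$ be a Lebesgue point of $Z_h^+$ such that the ball of radius $\rho$ around $(t_*,h(t_*))$, with the graph of $h$ removed, has $\mu$-mass $o(\rho)$. Almost every time has this property. Indeed, the projections to the time axis of $\mu$ restricted to $\{0<|x-h(t)|<\rho\}$ decrease to zero, and so do their densities.

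Put $\sigma=\dot h(t_*)$ and $\beta(e)=\beta_h^+(e)(t_*)$. Rescale around this point in the frame moving at speed $\sigma$, and take a weak limit $\nu'$ on the half-plane $x>0$, $t\in\R$. Bars now refer to $\nu'$. It has no dissipation, and it satisfies the last relation in \eqref{mveq} by the div-curl lemma. By \eqref{GG}, its flux through $x=0$ is the constant $\beta$. So every pair has a Lipschitz potential $P_e$ with
\begin{equation}\label{potential}
\partial_xP_e=\bar e,\qquad\partial_tP_e=\beta(e)-(\bar j-\sigma\bar e),\qquad P_e(t,0)=0 .
\end{equation}

Take limits of rescaled $V$-characteristics. By \eqref{GG} and the concavity of $\varpi$, through each point there is a forward and a backward curve whose flux vector lies in $\mathcal K_V$ as long as the curve stays in $x>0$. In particular:
\begin{equation}\label{monotone}
\text{if $j\le Ve$ on $\U$, then }\ \frac d{dt}P_e\ge\beta(e)\ \text{ along these curves.}
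\end{equation}

\smallskip\noindent\textbf{Step 2 (smallness).}
Let $\mathsf y^2=\overline{|u-k_*|^2}$ and $e=e_1^{A_1}(\cdot|k_*)$. By (R1) and \eqref{potential},
\begin{equation*}
\partial_tP_e\le C\delta'-c\,\mathsf y^2,\qquad|\partial_xP_e|\le C\mathsf y .
\end{equation*}
Along almost every line with speed $\pm\sqrt{\delta'}$, the derivative of $P_e$ is therefore at most $C\delta'$. Following such lines backward and forward to the boundary gives $|P_e|\le C\sqrt{\delta'}x$. Consequently,
\begin{equation*}
\int_t^{t+X}\!\!\int_0^X\mathsf y^2\le C\sqrt{\delta'}X^2\qquad\text{for all $t$ and $X$.}
\end{equation*}
The potential of $\eta(\cdot|k_*)$ is nonnegative and Lipschitz, so this averaged bound implies a pointwise one:
\begin{equation}\label{small}
\int_0^X\mathsf y^2(t,x)\,dx\le\varepsilon X\qquad\text{for all $X$ and almost all $t$.}
\end{equation}

\smallskip\noindent\textbf{Step 3 (a non-convex constraint).}
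Let $\phi(x)=2(1+x)^{-3}$. Let $\langle\cdot\rangle$ be integration against a subsequential limit, as $T\to\infty$, of the probability measures $\frac1T\int_0^T\int_0^\infty\phi\,\nu'_{t,x}\,dx\,dt$ on $\U$. Since $|P_e|\le Cx$, \eqref{potential} gives
\begin{equation}\label{average}
\langle j-\sigma e\rangle=\beta(e),\qquad\langle e\rangle=\lim\frac1T\int_0^T\!\!\int_0^\infty|\phi'|P_e\,dx\,dt .
\end{equation}
We claim that
\begin{equation}\label{claim}
\langle e\rangle=0\ \text{ and }\ j\le Ve\text{ for a continuous }V\quad\Longrightarrow\quad\langle j\rangle\le0 .
\end{equation}

Suppose that $\beta:=\beta(e)=\langle j\rangle>0$. Put $v=1+\max|V-\sigma|$ and $\epsilon=\beta/(8v)$. Since $\langle e\rangle=0$, there is a point with $P_e(t_1,x_1)>-\epsilon x_1$. Let $g_1$ be the forward curve from this point. By \eqref{monotone},
\begin{equation}\label{forward}
P_e(t,g_1(t))+\epsilon g_1(t)>\tfrac\beta2(t-t_1).
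\end{equation}
Thus $g_1$ never reaches the boundary, and $g_1(t)\ge c\beta(t-t_1)$. Fix $x_2$, and suppose that $P_e(t_2,x_2)<\epsilon x_2$ for some large $t_2$. The backward curve $g_2$ from this point satisfies
\begin{equation}\label{backward}
P_e(t,g_2(t))-\epsilon g_2(t)<-\tfrac\beta2(t_2-t),
\end{equation}
so $g_2(t)\ge c\beta(t_2-t)$. For large $t_2$ we have $g_1<g_2$ at $t_1$ and $g_1>g_2$ at $t_2$. Hence the curves meet, at some $x\le x_1+v(t_2-t_1)$. Subtracting \eqref{backward} from \eqref{forward} there gives
\begin{equation*}
\tfrac\beta2(t_2-t_1)<2\epsilon x\le2\epsilon x_1+\tfrac\beta4(t_2-t_1),
\end{equation*}
which fails for large $t_2$. So $\liminf_{t\to\infty}P_e(t,x_2)\ge\epsilon x_2$ for every $x_2$. By \eqref{average} this gives $\langle e\rangle\ge\epsilon$, a contradiction. This proves \eqref{claim}.

By \eqref{small}, $(\langle u\rangle,\langle\eta\rangle)$ is within $\varepsilon$ of $(k_*,\eta(k_*))$. The implicit function theorem provides $k$ with $|k-k_*|\le\varepsilon$ and $\langle e_i^{B_i}(\cdot|k)\rangle=0$ for $i=1,2$. By \eqref{R2}, the claim applies with $V=\lambda_i(k)+Me_i^{B_i}$, and yields
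\begin{equation}\label{Theta}
\bigl\langle\Theta_i^{B_i}(\cdot|k)\bigr\rangle\le0,\qquad i=1,2.
\end{equation}

\smallskip\noindent\textbf{Step 4 (the determinant).}
Let $\mathsf v=\langle|u-k|^2\rangle\le\varepsilon$. Let $w_i=l_i(k)\cdot(u-k)$, and let $F_i=l_i(k)\cdot(f(u)-f(k))-\sigma w_i$ be its flux in our frame. By the choice of $k$, we have $\langle w_i\rangle=O(\mathsf v)$ and $\beta(w_2)=\langle F_2\rangle=O(\mathsf v)$. Also $\Delta(\cdot|k)$ is a constant multiple of $w_1F_2-w_2F_1$. With $P=P_{w_2}$, the relations \eqref{mveq} and \eqref{potential} give
\begin{equation*}
\overline{w_1F_2-w_2F_1}=\bar w_1\bar F_2-\bar w_2\bar F_1=\beta(w_2)\bar w_1-\partial_t(P\bar w_1)-\partial_x(P\bar F_1).
\end{equation*}
Multiply by $\phi$ and average. Since $P$ vanishes at $x=0$,
\begin{equation*}
|\langle\Delta\rangle|\le C\mathsf v^2+C\limsup\frac1T\int_0^T\!\!\int_0^\infty\phi\,\frac{|P|}{1+x}\,|\bar F_1|\,dx\,dt .
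\end{equation*}
As $|\sigma-\lambda_1(k)|\le\varepsilon$, we have $|\bar F_1|\le\varepsilon|\bar w_1|+C\overline{|u-k|^2}$. To bound the contribution of the first term, use Cauchy--Schwarz and
\begin{equation*}
\int_0^\infty\phi\,\frac{P^2}{(1+x)^2}\,dx\le\int_0^\infty\frac{\phi(x)}{1+x}\int_0^x\bar w_2^2\,dy\,dx=\frac13\int_0^\infty\phi\,\bar w_2^2\,dy .
\end{equation*}
For the second term use $|P|\le\varepsilon x$, which follows from \eqref{small}. Altogether $|\langle\Delta\rangle|\le\varepsilon\mathsf v$.

Now (R3) and \eqref{Theta} give $c\mathsf v\le\varepsilon\mathsf v$, so $\mathsf v=0$ if $\delta'$ is small. By \eqref{average}, $\beta(e)=j(k)-\sigma e(k)$ for every pair, as desired.
\end{proof}

\section{Front tracking}\label{sec:fronts}

In this section $s$ denotes the strength of a wave, and $s^+=\max(s,0)$.

\subsection{Fronts and their velocities}

An \emph{$i$-front} with center $y$ near $k_*$ and small strength $s$ joins a left state $k_-$ to a right state $k_+$. For $s>0$ it is a \emph{rarefaction}: $k_\pm$ are obtained by flowing from $y$ along $r_i$ for time $\pm s/2$. For $s\le0$ it is a \emph{shock}:
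\begin{equation*}
k_\pm=y\pm\tfrac s2\,r_i(y,s^2),\qquad\text{with speed }\lambda_i(y,s^2).
\end{equation*}
Here $r_i(y,b)$ and $\lambda_i(y,b)$ are the analytic solutions of the Rankine--Hugoniot relation which equal $r_i(y)$ and $\lambda_i(y)$ at $b=0$, normalized by $l_i(y)\cdot r_i(y,b)=1$. They exist by the implicit function theorem, and depend only on $s^2$ because the relation is symmetric in the two states.

Every Rankine--Hugoniot jump with states near $k_*$ and speed near $\lambda_i(k_*)$ has this form, with $s$ of either sign. By Lax's formula \cite{Daf}, its entropy dissipation is $-s^3\mathsf m(y,s^2)$, where $\mathsf m$ is analytic and $\mathsf m(y,0)=\kappa_i(y)/12>0$.

\begin{lemma}\label{velocity}
There are constants $K_1,K_2$ and continuous functions $V_i$ on $\U$, equal to $\lambda_i$ near $k_*$, such that $\max V_1<\min V_2$ and
\begin{equation*}
j_i^{K_i}(u|k_*)-V_i(u)\,e_i^{K_i}(u|k_*)\le-c|u-k_*|^2\qquad\text{on }\U .
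\end{equation*}
\end{lemma}
\begin{proof}
By reflection it suffices to construct $V_1<\frac12(\lambda_1+\lambda_2)(k_*)$. Take $K_1=-K$ with $K$ large, and write $(e,j)$ for the corresponding pair. On $\mathcal B=\{e\ge0\}$ we have $|w|\le C/K$ and $0\le K\kappa_1w_1\le2+C/K$. Taylor expansion at $k_*$ gives
\begin{align*}
l_1\cdot(f(u)-f(k_*))-\lambda_1(u)w_1&=-\tfrac12w_1^2+b_1w_2^2+O(|w|^3),\\
q(u|k_*)-\lambda_1(u)\eta(u|k_*)&=\tfrac12(\lambda_2-\lambda_1)\kappa_2w_2^2-\tfrac16\kappa_1w_1^3+O\bigl(|w_2||w|^2+|w|^4\bigr).
\end{align*}
To check the cubic coefficient, differentiate along $r_1(k_*)$ and use $l_1(u)(Df(u)-\lambda_1(u))=0$. Hence on $\mathcal B$,
\begin{equation*}
j-\lambda_1(u)e\le-\tfrac16w_1^2-cKw_2^2+C|w_2||w|+C|w|^2/K\le-c|w|^2 .
\end{equation*}
The Hessian of the left side at $k_*$ is negative definite, so the bound extends to a closed neighborhood $\mathcal B'$ of $\mathcal B$. Extend $\lambda_1$ continuously from $\mathcal B'$ to $\U$, keeping it below $\frac12(\lambda_1+\lambda_2)(k_*)$, and subtract a large multiple of $\dist(u,\mathcal B')$. Since $e\le-c$ outside $\mathcal B'$, the resulting function has the required property.
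\end{proof}

\subsection{Entropy production of a front}

Give an $i$-front the weight jump
\begin{equation*}
\mathsf t=\kappa_i(k_*)A_i\,s\quad(s>0),\qquad\mathsf t=\kappa_i(k_*)K_i\,s\quad(s\le0),
\end{equation*}
and put $a_\pm=e^{\mp\mathsf t/2}$. If the front is placed on a curve $h$, its \emph{production} is
\begin{equation*}
\Pi=a_+\beta_h^+\bigl(\eta(\cdot|k_+)\bigr)-a_-\beta_h^-\bigl(\eta(\cdot|k_-)\bigr).
\end{equation*}
For $s\ne0$ define a pair $(\tilde e,\tilde j)$ by $s\tilde e=a_-\eta(\cdot|k_-)-a_+\eta(\cdot|k_+)$ and the same formula with $q$. Then
\begin{equation}\label{Pi}
\Pi=-s\,\beta_h^-(\tilde e)-a_+m_h .
\end{equation}
In each of the two cases, the formula defining $s\tilde e$ extends to an odd analytic function of $s$. Differentiating at $s=0$ gives, for the coefficients of the pairs,
\begin{equation}\label{tilde}
(\tilde e,\tilde j)=\kappa_i(y)\bigl(e_i^\theta(\cdot|y),j_i^\theta(\cdot|y)\bigr)+O(s^2),\qquad\theta=\frac{\mathsf t}{s\kappa_i(y)} .
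\end{equation}
In particular $\Pi\le C|s|$ for any curve of bounded speed.

\begin{lemma}\label{production}
There is $\delta_0>0$ such that the following holds for almost every time if $|y-k_*|+|s|\le\delta_0$. A rarefaction moving with speed $\lambda_i(y)$ has $\Pi\le Cs^3$. A shock moving along a $V_i$-characteristic has $\Pi\le0$.
\end{lemma}
\begin{proof}
For a rarefaction, (R1) and \eqref{tilde} give $\tilde j-\lambda_i(y)\tilde e\ge-Cs^2$ on $\U$. So $\beta_h^-(\tilde e)\ge-Cs^2$, and \eqref{Pi} gives the claim. Consider now a shock with $s<0$.

\smallskip\noindent\textbf{Step 1 (exact traces).}
Suppose that $Z_h^\pm$ are the flux vectors of the two sides of an $i$-shock with center $z$ and strength $-\sqrt b$. Let $|z-k_*|\le\delta$ and $0\le b\le\delta^2$, where $\delta$ is a small constant and $\delta_0\ll\delta^2$. We show that $\Pi\le0$. Symmetrizing \eqref{Pi} gives
\begin{equation*}
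\Pi(z,b)=|s|\,G(z,b)-\tfrac12(a_++a_-)\,b^{3/2}\mathsf m(z,b),
\end{equation*}
where $G$ is the mean of the two fluxes of $\tilde e$. It is even in the strength, hence analytic in $(z,b)$, with uniformly bounded derivatives. Also $|G|\le C\delta$, and $G(z,0)=\tilde j(z)-\lambda_i(z)\tilde e(z)$. By Lemma \ref{velocity} and \eqref{tilde}, the Hessian $G_{zz}$ is uniformly negative definite. Therefore
\begin{equation*}
\Pi_{zz}\le-c|s|+Cb^{3/2},\qquad\Pi_{bb}\le-cb^{-1/2},\qquad|\Pi_{zb}|^2\le C(s^2+b).
\end{equation*}

Let $\epsilon>0$ be small, depending only on these constants, and choose $\delta\ll\epsilon$. On the convex region $b^{3/2}\le\epsilon|s|$ we have $s^2+b\le(\delta^2+\epsilon)|s|b^{-1/2}$, so $\Pi$ is concave there. The region contains $(z,b)=(y,s^2)$. At that point $\Pi$ and its gradient vanish, because $\eta(u|k)$ and $q(u|k)$ vanish to second order at $u=k$. Hence $\Pi\le0$ on the region. Outside it, $\Pi\le C\delta|s|-c\epsilon|s|<0$.

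For $b=0$ this shows that $\tilde j-V_i\tilde e\le0$ within distance $\delta$ of $k_*$. Farther away the same inequality follows from Lemma \ref{velocity}, since $\delta_0\ll\delta^2$. Thus
\begin{equation}\label{continuous}
\tilde j-V_i\tilde e\le0\qquad\text{on }\U .
\end{equation}

\smallskip\noindent\textbf{Step 2 (general traces).}
Consider a time with $\Pi>0$. By \eqref{Pi}, we have $m_h\le C\delta_0$ and $\beta_h^-(\tilde e)>0$. By Theorem \ref{chars}, there is a probability measure $\rho$ on $\U$ such that $Z_h^-$ is within $\varpi(m_h)$ of $\int Z(V_i(u),u)\,d\rho$. Lemma \ref{velocity} and \eqref{tilde} give
\begin{equation*}
c\int|u-k_*|^2\,d\rho\le C\delta_0+C\varpi(C\delta_0).
\end{equation*}
So both $Z_h^\pm$ are as close as we like to $Z(\lambda_i(k_*),k_*)$ if $\delta_0$ is small. By Proposition \ref{traces}, $Z_h^\pm=Z(\dot h,k'_\pm)$ with $|k'_\pm-k_*|\le c\delta$.

If $k'_-\ne k'_+$, these states form a Rankine--Hugoniot jump with dissipation $m_h\ge0$, that is, an $i$-shock. Then Step 1 gives $\Pi\le0$. If $k'_-=k'_+$, then $m_h=0$, so $Z_h^-\in\mathcal K_{V_i}$, and \eqref{continuous} gives $\Pi\le0$. Either case contradicts $\Pi>0$.
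\end{proof}

\subsection{A minimization over profiles}

\begin{proposition}\label{unique}
Let $u_0$ be as in Theorem \ref{main} and equal to $k_*$ outside $[-R,R]$. If $\delta_*$ is small, the only limit state is $\delta_u$, where $u$ is the Glimm solution.
\end{proposition}
\begin{proof}
Choose $v$ with $|q(\cdot|k_*)|\le v\,\eta(\cdot|k_*)$ on $\U$ and $|V_i|\le v$. By the entropy inequality, $\nu=\delta_{k_*}$ for $|x|>R+vt$.

\smallskip\noindent\textbf{Step 1 (the functional).}
A \emph{profile} $U$ is a list of $n$ consecutive fronts leading from $k_*$ to $k_*$, with families $i_\alpha$, strengths $s_\alpha$, and positions $x_1\le\dots\le x_n$. We also write $U(x)$ for the resulting step function. Fronts $\alpha<\alpha'$ \emph{approach} if $i_\alpha>i_{\alpha'}$, or if $i_\alpha=i_{\alpha'}$ and one of them is a shock. Glimm's functional is
\begin{equation*}
\Upsilon=\sum_\alpha|s_\alpha|+M_0\sum_{\text{approaching}}|s_\alpha s_{\alpha'}| .
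\end{equation*}

The right state of a front is a $C^{1,1}$ function of its left state and strength. So two adjacent approaching fronts of strengths $s,s'$ can be \emph{resolved}: they can be replaced by a $1$-front followed by a $2$-front with the same outer states, and the total signed strength in each family changes by $O(|ss'|)$. Put $\mathsf c=|s|+|s'|-|s+s'|$ if the two fronts are of the same family, and $\mathsf c=0$ otherwise. Resolving changes the first sum in $\Upsilon$ by at most $-\mathsf c+C|ss'|$, and the second by at most $-|ss'|+C\Upsilon|ss'|$. Fix $M_0$ large and then $\delta_1\ll\delta_0$. If $\Upsilon\le\delta_1$, then
\begin{equation}\label{glimm}
\text{resolving lowers $\Upsilon$ by at least $\mathsf c+|ss'|$.}
\end{equation}
It changes $\sum\mathsf t_\alpha$ by $O(\mathsf c+|ss'|)$. Hence, for large $M_1$, resolving two fronts at the same position does not increase the weight
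\begin{equation*}
a(x)=\exp\Bigl(M_1\Upsilon-\sum_{x_\alpha<x}\mathsf t_\alpha\Bigr).
\end{equation*}
This weight is bounded above and away from zero. For $\zeta,\epsilon>0$ put
\begin{equation*}
\mathcal E(t,U)=\int a(x)\,\overline{\eta(\cdot|U(x))}(t,x)\,dx+\epsilon\,\mathsf P(U),\qquad
\mathsf P(U)=n+\sum_\alpha\Bigl(\frac{s_\alpha^+}\zeta\Bigr)^2+M_2\Upsilon .
\end{equation*}
Resolving keeps $n$ and raises $\sum(s_\alpha^+)^2$ by at most $C|ss'|$. By \eqref{glimm} we can choose $M_2=M_2(\zeta)$ so that it strictly lowers $\mathsf P$ when $ss'\neq0$.

Let $\Phi(t)$ be the minimum of $\mathcal E(t,U)$ over the profiles with $\Upsilon\le\delta_1$ and all $|x_\alpha|\le R+vt$. It is attained: the penalty bounds $n$, and for given families we minimize a continuous function on a compact set.

\smallskip\noindent\textbf{Step 2 (evolution).}
A minimizer has no front of strength zero, since such a front could be deleted. It has no adjacent approaching fronts at the same position, since they could be resolved. It has no rarefaction with $s_\alpha>2\zeta$, since splitting it into two halves at the same position preserves $\Upsilon$ and $a$ and lowers $\mathsf P$.

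Starting from a minimizer at time $t$, move the fronts as in Lemma \ref{production}. Adjacent fronts at the same position are either a $1$-front followed by a $2$-front, or two rarefactions of one family. In both cases their speeds are strictly increasing, so all fronts are strictly ordered for a short time. Apply the entropy inequality between consecutive fronts. The boundary terms are bounded positive multiples of the productions, so Lemma \ref{production} gives
\begin{equation*}
\limsup_{t'\downarrow t}\frac{\Phi(t')-\Phi(t)}{t'-t}\le C\sum_\alpha(s_\alpha^+)^3\le C\zeta^2 .
\end{equation*}
Keeping a minimizer fixed and using $\Pi\le C|s|$ shows that $\Phi(t)-Ct$ is nonincreasing. Hence the bound on the derivative can be integrated, and $\Phi(t)\le\Phi(0)+C\zeta^2t$.

\smallskip\noindent\textbf{Step 3 (conclusion).}
If $\delta_*\ll\delta_1$, there is a profile $U_0$ with $\Upsilon\le\delta_1$ and $\|U_0-u_0\|_{L^2}\le\zeta$. To find it, approximate $u_0$ by a step function and decompose each jump into two fronts. Choose $\epsilon$ with $\epsilon\mathsf P(U_0)\le\zeta^2$. By the initial conditions in Proposition \ref{mv}, $\Phi(0)\le C\zeta^2$. So for almost every $t$ there is a step function $U$ with $\TV(U)\le C\delta_1$ and
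\begin{equation*}
\iint|u-U(x)|^2\,\nu_{t,x}(du)\,dx\le C\zeta^2(1+t).
\end{equation*}
Let $\zeta\to0$ along a sequence. We conclude that $\nu$ is the Dirac mass at $\bar u$, and $\TV(\bar u(t,\cdot))\le C\delta_1$. By weak continuity the latter bound holds for all $t$, and by compactness $\bar u$ is continuous in $L^1$. It solves \eqref{pde} by Proposition \ref{mv}. If $\delta_1$ was chosen small enough, \cite[Theorem 1.1]{BG} identifies it with the Glimm solution.
\end{proof}

\subsection{Completing the proof of Theorem \ref{main}}

Run two copies of the process with the same Poisson clocks. If they agree initially on $[-RN,RN]$, then they agree on $[-(R-Ct)N,(R-Ct)N]$ up to time $Nt$, except with exponentially small probability. An error of this size changes entropies on macroscopic intervals by $o(N)$. The Glimm solution also has finite speed of propagation. So we may assume that $u_0=k_*$ outside a bounded interval, and in part 2 that the total initial relative entropy is $o(N)$.

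Suppose that part 1 fails. Then the event in question has probability $e^{-o(N)}$ along a subsequence. The space of Young measures is compact and metrizable. Covering it by finitely many small balls and diagonalizing, we find a limit state with $\int_0^T\int_{-T}^T\overline{|\cdot-u|}\ge\delta$. This contradicts Proposition \ref{unique}.

For part 2, the entropy inequality and part 1 show that $u^N\to u$ in $L^1_{\mathrm{loc}}$ in probability. Let $I=[-RN,RN]$. By Lemma \ref{balance} with $\cost=0$, we have $H_I(Nt)\le H_I(Nt')+C(t-t')N$ for $t'<t$. Average this over $t'$ close to $t$, and use \eqref{kosygina} and the $L^1$ continuity of $u$. This gives
\begin{equation*}
\limsup_{N\to\infty}\frac{H_I(Nt)}N\le\int_{-R}^R\eta(u(t,x))\,dx .
\end{equation*}
The expected number of particles in a macroscopic interval is Lipschitz in time, so it converges at time $t$ too. The function $\log\pi_t^N(\omega|_I)$ is affine in $\omega$, with coefficients of bounded variation. Hence $N^{-1}\E\log\pi_t^N(\omega(Nt)|_I)$ converges to the same integral. The relative entropy is the difference $H_I(Nt)-\E\log\pi^N_t(\omega(Nt)|_I)$, and is therefore $o(N)$. \qed

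\appendix

\section{Examples of regular densities}\label{app}

Here we prove Proposition \ref{examples}. Write $k_*=(k_1,k_2)$ and $z=u-k_*$. Let $\eta_i(u_i)$ be the relative entropy of the Bernoulli law with mean $u_i$ with respect to that with mean $k_i$. Put $q_i=u_i(1-u_i)\eta_i'-z_i$, so that $q_i'=(1-2u_i)\eta_i'$. For the model \eqref{example} we have $\Psi=u_2-u_1+\gamma u_1u_2$, and
\begin{equation}\label{qexample}
\eta(u|k_*)=\eta_1+\eta_2,\qquad q(u|k_*)=-(1-\gamma u_2)q_1+(1+\gamma u_1)q_2+\gamma z_1z_2 .
\end{equation}
Reflecting space and exchanging the lanes replaces $\gamma$ by $-\gamma$ and exchanges the two families. So it suffices to check (R1) and (R2) for $i=1$. We may multiply each $l_i$ by a positive number, since this only rescales the constants. We take $\alpha_1=\alpha_2=1$ and $\alpha_3=0$.

\subsection{Weak coupling}

Let $\gamma=0$ and $k_1,k_2\le\frac15$. Then $\lambda_1=-(1-2k_1)$ and $\lambda_2=1-2k_2$, and we take $l_1=(1,0)$, $l_2=(0,-1)$. We have
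\begin{equation*}
\Theta_1^\theta=z_1^2+\theta\bigl(\Xi(u_2)+O(z_1^2)\bigr),\qquad\Xi=q_2+(1-2k_1)\eta_2,\qquad\Xi'=2(1-k_1-u_2)\eta_2' .
\end{equation*}
Thus $\Xi$ decreases on $[0,k_2]$ to a nondegenerate minimum $0$, increases up to $1-k_1$, and then decreases to
\begin{equation*}
\Xi(1)=(1-2k_1)\log(1/k_2)-(1-k_2)\ge\tfrac35\log5-\tfrac45>0 .
\end{equation*}
So $\Xi$ is comparable to $z_2^2$. Condition (R1) follows for small $A_1>0$. For small $B_1<0$, on the set $\{e_1^{B_1}=0\}$ we have $|z_1|\le C|B_1|z_2^2$, which gives (R2). For small $B_i$ we also have $\Theta_1^{B_1}+\Theta_2^{B_2}\ge\frac12|z|^2$, which is (R3). The statement about $EL_0+L_1$ follows from stability under perturbations, after dividing the generator by $E$.

\subsection{Low density}

Let $k_1=k_2=\epsilon\to0$ with $|\gamma|<1$ fixed, and put $\mathsf L=\log(1/\epsilon)$. Constants are uniform in $\epsilon$, and $o(1)$ refers to $\epsilon\to0$. Direct computation gives $\lambda_1=-(1-2\epsilon)(1-\gamma\epsilon)+O(\epsilon^2)$, $l_1=(1,O(\epsilon))$, and
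\begin{equation}\label{Theta0}
\Theta_1^0=z_1^2+\gamma(1-z_1)z_1z_2+O(\epsilon|z|^2),\qquad
\Theta_2^0=z_2^2-\gamma(1-z_2)z_1z_2+O(\epsilon|z|^2).
\end{equation}
In particular, $k_*$ is strictly hyperbolic and genuinely nonlinear. We use the elementary bounds
\begin{equation*}
c\,\mathsf Lz_i^2\le\eta_i\le C\min\bigl(z_i^2/\epsilon,\ \mathsf L|z_i|\bigr),\qquad-Cz_i^2\le q_i\le\eta_i .
\end{equation*}
The first is contained in \cite[Theorem 1]{Ho}. The lower bound on $q_i$ holds because $q_i\ge0$ on $[0,\frac12]$ and $q_i\ge-1$.

We have $\Theta_1^\theta=\Theta_1^0+\theta\mathsf R$, where $\mathsf R=q(u|k_*)-\lambda_1\eta(u|k_*)$ satisfies $|\mathsf R|\le C|z|^2/\epsilon$. Put
\begin{equation*}
\mathsf d=(1-2\epsilon)\eta_1-q_1=\int_\epsilon^{u_1}2(y-\epsilon)\eta_1'(y)\,dy .
\end{equation*}
Then \eqref{qexample} gives
\begin{equation*}
\mathsf R=(1-\gamma\epsilon)\mathsf d+\gamma z_2q_1+(1+\gamma u_1)q_2-\lambda_1\eta_2+O(|z|^2).
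\end{equation*}
If $z_1\le0$, the first two terms are $O(|z|^2)$. If $z_1>0$, then $\mathsf d\ge z_1\eta_1$ by Chebyshev's integral inequality. Moreover, $\eta_1/z_1\le\eta_2/|z_2|$ whenever $|z_2|\ge z_1$, by convexity and because the relative entropy at $\epsilon-y$ is at least that at $\epsilon+y$. Hence $|z_2|\eta_1\le\max(\mathsf d,z_1\eta_2)$. In all cases
\begin{equation}\label{Rbound}
\mathsf R\ge\bigl(1-|\gamma||z_1|-C\epsilon\bigr)\eta_2-C|z|^2 .
\end{equation}

For (R1) take $A_1=\mathsf L^{-1/2}$. By \eqref{Theta0} and \eqref{Rbound},
\begin{equation*}
\Theta_1^{A_1}\ge z_1^2-2|z_1z_2|+c\,\mathsf L^{1/2}z_2^2-o(1)|z|^2\ge c|z|^2 .
\end{equation*}
Take $B_1=-\vartheta\epsilon$ with a small constant $\vartheta>0$, and choose $B_2$ symmetrically. Since $|z_2-z_1|\le1$,
\begin{equation*}
\Theta_1^{B_1}+\Theta_2^{B_2}\ge|z|^2-|z_1z_2|-C(\vartheta+\epsilon)|z|^2\ge\tfrac14|z|^2,
\end{equation*}
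which is (R3). On $\{e_1^{B_1}=0\}$ we have $z_1=\vartheta\epsilon(\eta_1+\eta_2)+O(\epsilon z_2)$. As $\epsilon\eta_1=o(|z_1|)$, this gives
\begin{equation*}
|z_1|\le(1+o(1))\vartheta\epsilon\eta_2+C\epsilon|z_2|\le C\epsilon\mathsf L|z_2| .
\end{equation*}
Since $z_2^2=o(\eta_2)$, it follows that $\Theta_1^0\le(|\gamma|+o(1))\vartheta\epsilon\eta_2$, while $\mathsf R\ge(1-o(1))\eta_2$. Therefore
\begin{equation*}
\Theta_1^{B_1}\le-\bigl(1-|\gamma|-o(1)\bigr)\vartheta\epsilon\eta_2,
\end{equation*}
which proves (R2). \qed

\begin{remark}
These examples do not reduce to scalar equations. Normalize $r_2=(\xi,1)$ and $l_1=(1,-\xi)$. In both regimes above $\xi$ is small, it is nonzero for $\gamma\ne0$, and $l_1\cdot f''(r_2,r_2)=2\xi\bigl(1+\gamma(1-u_1)+O(\xi)\bigr)\ne0$. The same holds for the other family. So the rarefaction curves are not straight and the system is not of Temple class.
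\end{remark}

\begin{thebibliography}{BGRS}
\bibitem[BGRS]{BGRS} C.~Bahadoran, H.~Guiol, K.~Ravishankar, E.~Saada, \emph{Euler hydrodynamics of one-dimensional attractive particle systems}, Ann. Probab. 34 (2006).
\bibitem[BP]{BP} A.~Borodin, L.~Petrov, \emph{Inhomogeneous exponential jump model}, Probab. Theory Related Fields 172 (2018). arXiv:1703.03857.
\bibitem[Br]{Br} A.~Bressan, \emph{Hyperbolic systems of conservation laws}, Oxford University Press, 2000.
\bibitem[BG]{BG} A.~Bressan, G.~Guerra, \emph{Unique solutions to hyperbolic conservation laws with a strictly convex entropy}, arXiv:2305.10737.
\bibitem[CKaV]{CKaV} G.~Chen, M.-J.~Kang, A.~Vasseur, \emph{From Navier--Stokes to BV solutions of the barotropic Euler equations}, preprint, 2024.
\bibitem[CKV]{CKV} G.~Chen, S.~Krupa, A.~Vasseur, \emph{Uniqueness and weak-BV stability for $2\times2$ conservation laws}, Arch. Ration. Mech. Anal. 246 (2022).
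\bibitem[CKK]{CKK} M.~Choe, M.-J.~Kang, C.~Kim, \emph{Hydrodynamic limit of the Boltzmann equation toward generic Riemann solutions with shocks}, arXiv:2605.24392.
\bibitem[Daf]{Daf} C.~Dafermos, \emph{Hyperbolic conservation laws in continuum physics}, 4th ed., Springer, 2016.
\bibitem[DOW]{DOW} C.~De Lellis, F.~Otto, M.~Westdickenberg, \emph{Minimal entropy conditions for Burgers equation}, Quart. Appl. Math. 62 (2004).
\bibitem[FT]{FT} J.~Fritz, B.~T\'oth, \emph{Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas}, Comm. Math. Phys. 249 (2004).
\bibitem[GKS]{GKS} N.~Georgiou, R.~Kumar, T.~Sepp\"al\"ainen, \emph{TASEP with discontinuous jump rates}, ALEA 7 (2010).
\bibitem[Gl]{Gl} J.~Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965).
\bibitem[GKV]{GKV} W.~Golding, S.~Krupa, A.~Vasseur, \emph{Sharp $a$-contraction estimates for small extremal shocks}, J. Hyperbolic Differ. Equ. 20 (2023).
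\bibitem[Ho]{Ho} W.~Hoeffding, \emph{Probability inequalities for sums of bounded random variables}, J. Amer. Statist. Assoc. 58 (1963).
\bibitem[KL]{KL} C.~Kipnis, C.~Landim, \emph{Scaling limits of interacting particle systems}, Springer, 1999.
\bibitem[KST]{KST} C.~Klingenberg, G.~Sch\"utz, B.~T\'oth (organizers), \emph{Particle systems with several conservation laws: fluctuations and hydrodynamic limit}, Oberwolfach Report 22/2005.
\bibitem[Ko]{Ko} E.~Kosygina, \emph{The behavior of the specific entropy in the hydrodynamic scaling limit}, Ann. Probab. 29 (2001).
\bibitem[Kr]{Kr} S.~Krupa, \emph{The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture}, arXiv:2609.09353.
\bibitem[Lan]{Lan} C.~Landim, \emph{Hydrodynamical limit for space inhomogeneous one-dimensional totally asymmetric zero-range processes}, Ann. Probab. 24 (1996).
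\bibitem[LV]{LV} N.~Leger, A.~Vasseur, \emph{Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations}, Arch. Ration. Mech. Anal. 201 (2011).
\bibitem[PSa]{PSa} V.~Popkov, M.~Salerno, \emph{Hydrodynamic limit of multichain driven diffusive models}, Phys. Rev. E 69 (2004).
\bibitem[PS]{PS} V.~Popkov, G.~Sch\"utz, \emph{Shocks and excitation dynamics in a driven diffusive two-channel system}, J. Stat. Phys. 112 (2003).
\bibitem[RS]{RS} A.~R\'akos, G.~Sch\"utz, \emph{Exact shock measures and steady-state selection in a driven diffusive system with two conserved densities}, J. Stat. Phys. 117 (2004).
\bibitem[Rez]{Rez} F.~Rezakhanlou, \emph{Hydrodynamic limit for attractive particle systems on $\Z^d$}, Comm. Math. Phys. 140 (1991).
\bibitem[Ta]{Ta} L.~Talamini, \emph{Strong traces for solutions of $2\times2$ nonlinear hyperbolic systems}, arXiv:2606.23497.
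\bibitem[TV]{TV} B.~T\'oth, B.~Valk\'o, \emph{Onsager relations and Eulerian hydrodynamic limit for systems with several conservation laws}, J. Stat. Phys. 112 (2003).
\bibitem[Var]{Var} S.~R.~S.~Varadhan, \emph{Large deviations for the asymmetric simple exclusion process}, Adv. Stud. Pure Math. 39 (2004).
\bibitem[Va]{Va} A.~Vasseur, \emph{Strong traces for solutions of multidimensional scalar conservation laws}, Arch. Ration. Mech. Anal. 160 (2001).
\bibitem[Yau]{Yau} H.-T.~Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991).
\end{thebibliography}

\end{document}
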